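\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem*{propA}{Proposition A}
\newtheorem*{propB}{Proposition B}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\tr}{\operatorname{tr}}

\title{On the Homology of a Typical Intersection of Real Quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We find the asymptotics of the mean total Betti number of the solution set of $k$ random quadratic equations and inequalities in $n$ real variables, for fixed $k\ge3$ and $n\to\infty$. For equations it is $n+c_kn^{(k-1)/2}+o(n^{(k-1)/2})$ with $c_k>0$. The proof rests on a scaling limit for linear families of random symmetric operators.
\end{abstract}

\section{Introduction}

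The topology of the common zeros of a few quadratic forms is governed by the spectra of their linear combinations. Agrachev's paper \cite{Ag} on multiple eigenvalues laid the ground for a study of the homological invariants of such families, and the spectral sequence of \cite{AgLe} expresses the homology of the zero set through them. For $k$ forms in $n$ variables this leads to the bound $O(n^{k-1})$ on the total Betti number \cite{Le1}; the first polynomial bound is due to Barvinok \cite{Ba}. These results concern the worst case. Here we determine what happens on average.

Take $k\ge3$ independent forms from the Gaussian orthogonal ensemble, and let $X\subset\RP^{n-1}$ be their common zero set. Our main result, Theorem~2, says that the total Betti number of $X$ satisfies
$$
\E\,b(X)=n+c_kn^{\frac{k-1}2}+o\bigl(n^{\frac{k-1}2}\bigr),\qquad 0<c_k<\infty .
$$
The classes counted by the second term lie in degrees within roughly $\sqrt{\log n}$ of the middle one. The theorem covers systems with inequalities as well.

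For $k=2$, Lerario \cite{Le2} proved that $\E\,b(X)\sim n$, and Lerario and Lundberg \cite{LeLu} found the next term $2\sqrt{n/\pi}$. They also showed, for every $k$, that the mean Betti numbers far from the middle degree tend to 1. The mean Euler characteristic was computed by B\"urgisser \cite{Bu}. As far as we know, for $k\ge3$ even the order of growth of $\E\,b(X)$ was unknown.

The first two cases show where the difficulty appears. Linear combinations of two forms are parametrized by a circle, and $b(X)-n$ is essentially half the number of degenerate forms on it. The mean of this number is given by an integral. For three forms the degenerate combinations fill a plane curve of degree $n$, and $b(X)-n$ is essentially twice the number of its ovals, which no local formula counts. As a by-product we show that the mean number of ovals of a random determinantal curve is asymptotically proportional to its degree. From four forms on, multiple zero eigenvalues occur as well.

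We cut the space of linear combinations into cells of size $L/\sqrt n$ and show that the homology is almost additive. Over one cell the family can be replaced by a family of matrices of bounded size, and the latter has a limit in law. Cutting into cells and producing small components by a local event are ideas of Nazarov and Sodin \cite{NaSo}. Bounding mean Betti numbers by critical points follows Gayet and Welschinger \cite{GaWe}; see also \cite{Wi}. In those works the dimension is fixed and the random function is Gaussian. Here the dimension grows and the limit is built from eigenvalues. The scaling is that of parametric level statistics \cite{SiAl}, and a limit of characteristic polynomials in one variable was constructed in \cite{CNN}. We do not compute $c_k$, and we do not prove that $b(X)$ concentrates at its mean.

Section~2 contains the topological reduction and a formula for counting critical points. Theorems 1 and 2 are stated and proved in Section~3. Two estimates for random matrices are placed in the appendices.

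\smallskip
All (co)homology has coefficients in $\mathbb Z_2$. We write $b_j$ for Betti numbers, $b=\sum b_j$, and $d=k-1$. The constants $C,c>0$ and those in $O(\cdot)$ depend only on $k$, and $n$ is assumed large. ``Tight'' means bounded in probability uniformly in $n$.

\section{Preliminaries}

Let $A(p)$, $p\in P$, be a continuous family of real symmetric $n\times n$ matrices, and let $i(p)$ be the number of positive eigenvalues of $A(p)$. Put
$$
B_P=\{(p,[x])\in P\times\RP^{n-1}:\langle A(p)x,x\rangle>0\}.
$$
The fiber $B_p$ retracts onto a linear $\RP^{i(p)-1}$. All its cohomology comes from $\RP^{n-1}$, so the restriction $H^\cdot(B_P)\to H^\cdot(B_p)$ is onto.

A {\it box} is a product of closed intervals, some of which may be points, contained in a coordinate orthant. Its {\it base vertex} $p_0$ is the vertex nearest to the origin. For a box $P$ we set
$$
\beta_j(P)=\dim H^j(B_P,B_{p_0})=b_j(B_P)-b_j(B_{p_0}),\qquad
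\beta(P)=b(B_P)-i(p_0).
$$

\begin{prop}
{\rm(a)} Let $A$ be affine, and let a hyperplane parallel to a facet cut the box $P$ into $P_1,P_2$ with common facet $P_{12}$. Then
$$
|\beta(P)-\beta(P_1)-\beta(P_2)|\le\beta(P_{12}),\qquad
\beta_j(P)\le\beta_j(P_1)+\beta_j(P_2)+\beta_{j-1}(P_{12}).
$$
{\rm(b)} Let $A=\left(\begin{smallmatrix}M&V\\V^T&A_0\end{smallmatrix}\right)$, where $M$ is invertible on a box. Then the families $A$ and $A_0-V^TM^{-1}V$ have the same $\beta$ on this box.

\noindent{\rm(c)} Let $A$ be affine, let $P$ be a compact polyhedron of dimension at most $d$, and let $\mu\le i\le\mu'$ on $P$. Then $H^j(P\times\RP^{n-1})\to H^j(B_P)$ is an isomorphism for $j<\mu-1$, and $H^j(B_P)=0$ for $j\ge\mu'+d$.
\end{prop}
{\bf Proof.} (a) Let $P_1$ contain the base vertex of $P$. Then $P_2$ and $P_{12}$ have a common base vertex $p$. Apply the Mayer--Vietoris sequence relative to $B_p$, and note that
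$$
\dim H^j(B_P,B_p)-\dim H^j(B_{P_1},B_p)=b_j(B_P)-b_j(B_{P_1})=\beta_j(P)-\beta_j(P_1).
$$

(b) The box is contractible, so a continuous change of basis turns $A$ into the direct sum of $A_0-V^TM^{-1}V$ and a constant diagonal matrix with entries $\pm1$. It remains to see what happens when $\pm z^2$ is added to a family of forms $q(x)$. Adding $-z^2$ changes neither $i$ nor the homotopy type of $B_P$. Adding $z^2$ increases $i$ by one and gives a space $B^+\supset B_P$. The set $B^+\setminus B_P=\{(p,x):q(x)+1>0\}$ is contractible, and $B_P$ has the neighborhood $\{q(x)>0\}$ in $B^+$, which is a line bundle. The Thom isomorphism gives $b(B^+)=b(B_P)+1$.

(c) For small $\epsilon>0$, the semialgebraic set $B_P$ is homotopy equivalent to its compact part $\{\langle Ax,x\rangle\ge\epsilon|x|^2\}$. The fiber of this part retracts onto $\RP^{i_\epsilon(p)-1}$, where $i_\epsilon$ counts the eigenvalues that are at least $\epsilon$. By compactness, $\mu\le i_\epsilon\le\mu'$. The Leray spectral sequence of the projection to $P$ has
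$$
E_2^{s,j}=H^s(\{i_\epsilon>j\}).\eqno(1)
$$
Both claims follow from (1) and from comparison with $P\times\RP^{n-1}$. \qquad$\square$

\medskip
Let $A$ be affine on a box $F$ of dimension $f\ge1$. Denote by $\partial_1,\dots,\partial_f$ the derivatives along its edges, in the order of the coordinates. A {\it critical point} of $F$ is a solution $(p,[x])\in F\times\RP^{n-1}$ of
$$
A(p)x=0,\qquad\langle\partial_sA\,x,x\rangle=0,\quad s=1,\dots,f-1.\eqno(2)
$$
Let $N(F)$ be the number of critical points. We say that $A$ is {\it generic} on a box if it is invertible at the vertices and, for every face of positive dimension, all solutions of (2) are nondegenerate and lie over the relative interior of that face. The box itself counts as a face.

\begin{prop}
If $A$ is generic on a box $P$, then $\beta(P)\le\sum_FN(F)$, where $F$ runs over the faces of positive dimension.
\end{prop}
{\bf Proof.} By genericity, $0$ is a regular value of $\langle A(p)x,x\rangle$ over every face. Hence $W=\{\langle A(p)x,x\rangle\ge0\}\subset P\times\RP^{n-1}$ is a compact manifold with corners, homotopy equivalent to $B_P$.

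Write $P=P'\times I$, where $I$ is the last edge and $P'$ is identified with the facet through the base vertex. Consider the distance $t$ from $P'$ as a function on $W$. Its critical points on the strata of $W$ are the solutions of (2) for the faces $F'\times I$. They are nondegenerate and do not lie over the ends of $I$. Their Lagrange multipliers for the other active constraints are nonzero, since otherwise we would have a solution of (2) on the boundary of a larger face.

By Morse theory on manifolds with corners \cite{GoMa}, passing such a point attaches at most one cell. Thus $b(B_P)-b(B_{P'})\le\sum_{F'}N(F'\times I)$. Now use induction on $\dim P$. \qquad$\square$

\medskip
Let $Q_1,\dots,Q_k$ be symmetric matrices, $q_s(x)=\langle Q_sx,x\rangle$, and $0\le l\le k$. We study the set
$$
X=\{[x]\in\RP^{n-1}:q_1(x)=\dots=q_l(x)=0,\ q_{l+1}(x)\le0,\dots,q_k(x)\le0\}
$$
by means of the family $Q_\omega=\sum\omega_sQ_s$. Let $\Omega$ be the part of the boundary of $[-1,1]^k$ where $\omega_{l+1},\dots,\omega_k\ge0$. Then $b(\Omega)=2$ for $l=k$ and $b(\Omega)=1$ for $l<k$. The set $\Omega$ is the union of $k2^l$ unit boxes of dimension $d$. Put
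$$
\Delta=1+\max_{\Omega}\,\Bigl|i-\frac n2\Bigr|,\qquad\mathcal R=\Delta+\sum_F\beta(F),
$$
where $F$ runs over the proper faces of these boxes.

\begin{prop}
Let $w\ge4$, and let $P$ run over the unit boxes of $\Omega$. Then
\begin{gather*}
b(X)=b(\Omega)\frac n2+\sum_P\beta(P)+O(\mathcal R),\\
\sum_{|j-\frac n2|\le w}b_j(X)=\sum_P\beta(P)+O\Bigl(\mathcal R+w+\sum_P\sum_{|j-\frac n2|>\frac w2}\beta_j(P)\Bigr).
\end{gather*}
\end{prop}
{\bf Proof.} As in \cite{AgLe}, the projection $B_\Omega\to\RP^{n-1}\setminus X$ is a homotopy equivalence. Indeed, projecting the vector $(q_1(x),\dots,q_k(x))$ orthogonally onto the cone over $\Omega$ and normalizing gives a section, and the cones over the fibers are convex.

Let $\varrho$ be the rank of $H^\cdot(\RP^{n-1})\to H^\cdot(B_\Omega)$. Alexander duality and the exact sequence of the pair give
$$
b_{n-1-j}(X)=\mathbf 1_{\{\varrho\le j<n\}}+b_{j-1}(B_\Omega)-\mathbf 1_{\{1\le j\le\varrho\}}.\eqno(3)
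$$
In particular, $b(X)=n-2\varrho+b(B_\Omega)$.

Put $\mu=\min_\Omega i$. By Proposition~1(c), $\varrho=n/2+O(\Delta)$. In each degree $j<\mu-1$, the Betti number of $B_{\Omega'}$ is $O(1)$ for every subcomplex $\Omega'\subset\Omega$. For $\Omega'=\Omega$ these Betti numbers add up to $b(\Omega)n/2+O(\Delta)$. Also $\beta_j(P)=0$ in these degrees.

In the remaining degrees, for any unit box or face $F$,
$$
\sum_{j\ge\mu-1}|b_j(B_F)-\beta_j(F)|=O(\Delta).
$$
By Mayer--Vietoris, $\sum_{j\ge\mu-1}b_j(B_{\Omega'})=O(\mathcal R)$ whenever $\Omega'$ is a union of proper faces. Adding the boxes $P$ one at a time and using Mayer--Vietoris again, we get
$$
\sum_{j\ge\mu-1}\Bigl|b_j(B_\Omega)-\sum_P\beta_j(P)\Bigr|=O(\mathcal R).
$$
Together with (3), this gives both formulas. \qquad$\square$

\medskip
From now on $Q_1,\dots,Q_k$ are independent GOE matrices. That is, their entries on and above the diagonal are independent centered Gaussian variables, of variance 2 on the diagonal and 1 off it. We write $\rho_n\sim\sqrt n/\pi$ for the mean density of their eigenvalues at $0$. All boxes in $\mathbb R^k$ will lie on the boundary of $[-1,1]^k$.

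Let $F$ be such a box, with edge directions $e_1,\dots,e_f$, and let $\omega\in F$. Orthonormalize $\omega,e_1,\dots,e_f$, in this order, to get $\hat\omega,\hat e_1,\dots,\hat e_f$. The matrices $Q_{\hat\omega}$ and $G_s=Q_{\hat e_s}$ are again independent GOE. For bounded $u\in\mathbb R^f$, the family at the point $\omega+n^{-1/2}\sum u_se_s$ is a positive multiple of
$$
\sqrt n\,Q_{\hat\omega}+\sum_{s=1}^fy_sG_s,\qquad y=\frac{Tu}{|\omega|+n^{-1/2}\langle\alpha,u\rangle}.\eqno(4)
$$
Here $\alpha_s=\langle e_s,\hat\omega\rangle$, and $T=(\langle\hat e_s,e_t\rangle)$ is upper triangular with $\|T^{\pm1}\|\le C$.

We need the law of (4) as seen from a critical point. Let $\mathbb P'$ be the law of the family
$$
\begin{pmatrix}\Lambda+Y(y)&v(y)\\v(y)^T&\gamma y_f\end{pmatrix},\qquad Y(y)=\sum y_sG'_s,\quad v(y)=\sum y_sv_s,\eqno(5)
$$
whose ingredients are independent and distributed as follows. The $G'_s$ are GOE matrices of size $n-1$, the $v_s$ are standard Gaussian vectors, and $\gamma$ is a centered Gaussian variable of variance 2. The matrix $\Lambda/\sqrt n$ has the GOE law reweighted by the absolute value of the determinant. Put
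$$
H=\bigl(v_s^T\Lambda^{-1}v_t\bigr)_{s,t\le f},\qquad H'=(H_{st})_{s,t<f},\qquad J=|\gamma\det H'|,
$$
with $\det H'=1$ when $f=1$.

\begin{prop}
On any given box, the family $Q_\omega$ is almost surely generic. Consider a measurable property of critical points of $F$ that is invariant under orthogonal changes of basis in $\mathbb R^n$. The mean number of critical points with this property is
$$
\rho_n\,n^{\frac{f-1}2}\int_F\kappa(\omega)\,\E'[J;\ \text{the property holds}]\,d\omega,\qquad c\le\kappa\le C.
$$
\end{prop}
{\bf Proof.} The vectors $\omega,e_1,\dots,e_f$ are independent. So, for fixed $(\omega,x)$, the left-hand sides of (2) form a surjective linear function of $Q_1,\dots,Q_k$. Genericity follows from Sard's theorem.

We use the Kac--Rice formula \cite{AzWs}. Since the Gaussian space is finite dimensional, it is an instance of the coarea formula and holds with arbitrary nonnegative measurable weights. By orthogonal invariance we may take $x$ to be the last basis vector. Conditioning on (2) gives (5), except that $Q'=\Lambda/\sqrt n$ is an unweighted GOE matrix.

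Passing to $\hat\omega,\hat e_s$ multiplies the intensity by a factor between $c$ and $C$. (The scaling by $|\omega|$ contributes $|\omega|^{-n}$ to the density and $|\omega|^{n-f}$ to the Jacobian.) After this, the Gaussian density at zero is $(4\pi)^{-(f-1)/2}$ times the density $p_n$ of $Q_{\hat\omega}x$ at zero. With $V=(v_1,\dots,v_{f-1})$, the absolute value of the Jacobian is
$$
2^{f-1}\Bigl|\gamma\det\begin{pmatrix}Q'&V\\V^T&0\end{pmatrix}\Bigr|=2^{f-1}\,n^{\frac{f-1}2}\,|\det Q'|\,J .
$$
Finally, the same formula applied to the equation $(Q-z)x=0$ gives $\rho_n=\mathrm{vol}(\RP^{n-1})\,p_n\,\E|\det Q'|$. \qquad$\square$

\medskip
For an invertible symmetric matrix $\Lambda$ we put
$$
\sigma(\Lambda)=|\tr\Lambda^{-1}|+(\tr\Lambda^{-2})^{1/2}.
$$
In the notation of (5) we also set
$$
D(y)=\det\bigl(I+\Lambda^{-1}Y(y)\bigr),\qquad K(y)=v(y)^T\bigl(\Lambda+Y(y)\bigr)^{-1}v(y).\eqno(6)
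$$
We write $\|\cdot\|_r$ for the maximum norm on the complex ball $|y|\le r$. Proposition~A in Appendix~A controls $D$ and $K$ in terms of $\sigma(\Lambda)$ alone, whatever the size of $\Lambda$. Proposition~B in Appendix~B controls $\sigma(\Lambda)$.

\section{Main Results}

We start with a single unit box.

\begin{theorem}
Let $P=[0,1]^d\times\{1\}$. Then $n^{-d/2}\,\E\beta(P)$ has a finite positive limit $\alpha_k$. If $w_n/\sqrt{\log n}\to\infty$, then
$$
\sum_{|j-\frac n2|>w_n}\E\beta_j(P)=o(n^{d/2}).
$$
\end{theorem}
{\bf Proof.} The first step is to control the weight $J$ in Proposition~4.

\begin{lemma}
The variables $J$ are uniformly integrable under $\mathbb P'$ as $n\to\infty$.
\end{lemma}
{\bf Proof.} Since $\gamma$ is independent of $H'$, it is enough to treat $\det H'$, and we may assume $g=f-1\ge1$. Let $\mathbb P''$ be $\mathbb P'$ reweighted by $|\det H'|$. It suffices to show that $\det H'$ is tight under $\mathbb P''$. Indeed, $\mathbb P''(|\det H'|\le t)\le t/\E'|\det H'|$, so tightness bounds $\E'|\det H'|$. Then
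$$
\E'[|\det H'|;|\det H'|>t]\le C\,\mathbb P''(|\det H'|>t).
$$

Choose a basis, depending on $V$ only, in which the columns of $V$ span the last $g$ coordinates. Write $Q'=\left(\begin{smallmatrix}Q''&W\\W^T&Z\end{smallmatrix}\right)$ accordingly. Then
$$
|\det Q'|\,|\det(V^TQ'^{-1}V)|=\det(V^TV)\,|\det Q''| .
$$
Hence $V,Q'',W,Z$ are independent under $\mathbb P''$. The law of $V$ is reweighted by $\det V^TV$, the law of $Q''$ by $|\det Q''|$, and $W,Z$ keep their Gaussian laws. With $\Lambda''=\sqrt n\,Q''$ we have
$$
|\det H'|=\frac{n^{-g}\det V^TV}{|\det(n^{-1/2}Z-W^T\Lambda''^{-1}W)|}.
$$

The determinant $\det V^TV$ is a product of $g$ independent $\chi^2$ variables, and reweighting adds two degrees of freedom to each. So the numerator is tight.

Diagonalize $\Lambda''$, listing first its $g$ smallest positive eigenvalues $\lambda_1,\dots,\lambda_g$. They are tight by Proposition~B(c), applied with $n-g$ in place of $n$. Given $\Lambda''$ and $Z$, the determinant in the denominator is a polynomial of degree $2g$ in the entries of $W$. By the Cauchy--Binet formula it contains the monomial $\pm W_{11}^2\cdots W_{gg}^2/(\lambda_1\cdots\lambda_g)$. Expanding in Hermite polynomials, we see that its $L^2$ norm is at least $(\lambda_1\cdots\lambda_g)^{-1}$.

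The Carbery--Wright inequality \cite{CaWr} states that a nonzero polynomial $p$ of degree $m$ in any number of Gaussian variables satisfies $\mathbb P(|p|\le\epsilon\|p\|_2)\le C_m\epsilon^{1/m}$. So the reciprocal of the denominator is tight. \qquad$\square$

\medskip
Lemma~1 and Propositions 2 and 4 show that any box $F$ with edge lengths $\ell_1,\dots,\ell_f$ satisfies
$$
\E\beta(F)\le C\prod_{s=1}^f(1+\ell_s\sqrt n).\eqno(7)
$$

\begin{lemma}
Fix $L$. The variables $\beta(\Pi)$, where $n$ varies and $\Pi$ runs over the boxes with edges at most $L/\sqrt n$, are uniformly integrable.
\end{lemma}
{\bf Proof.} By Proposition~2 it suffices to treat $N(F)$ for a face $F$ of $\Pi$. Call a critical point {\it $\delta$-isolated} if no other solution of (2) lies over the ball of radius $\delta/\sqrt n$ around it in the affine hull of $F$. There are at most $C(1+L/\delta)^f$ such points. We show that the mean number of the other critical points tends to zero with $\delta$, uniformly in $n$ and $F$. This will prove the lemma.

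Consider the event
$$
\mathcal G_r=\{\|D-1\|_r\le1/2,\ \|K\|_r\le1\}.
$$
By Propositions A and B(c), $\mathbb P'(\mathcal G_r)\to1$ as $r\to0$, uniformly in $n$. On $\mathcal G_r$ the block $\Lambda+Y(y)$ in (5) is invertible for $|y|\le r$, and its Schur complement is
$$
\psi(y)=\gamma y_f-K(y),\qquad K(y)=y^THy+O(|y|^3/r^3)\quad(|y|\le r/2).\eqno(8)
$$
The matrix (5) is degenerate exactly where $\psi=0$. There its kernel is spanned by $x=(-(\Lambda+Y)^{-1}v,1)$, and a derivative of $\psi$ is the value on $x$ of the corresponding derivative of (5). So, in the coordinates $u$ of (4), the nearby critical points are the zeros of
$$
\Psi=(\psi,\partial_{u_1}\psi,\dots,\partial_{u_{f-1}}\psi).
$$

Since $T$ is triangular, the hyperplane $u_f=0$ corresponds to $y_f=0$. It follows from (8) that the Jacobian of $\Psi$ at $u=0$ has absolute value at least $cJ$. If $|\gamma|\le1/\eta$, Cauchy's estimates bound the $C^2$ norm of $\Psi$ on a ball around the origin, the bound and the radius depending only on $r$ and $\eta$. The inverse function theorem then gives $\delta=\delta(r,\eta)>0$ such that
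$$
\mathcal G_r,\quad|\gamma|\le1/\eta,\quad J\ge\eta\quad\Longrightarrow\quad\text{the point is $\delta$-isolated}.\eqno(9)
$$
By Proposition~4, the mean number of points that are not $\delta$-isolated is at most
$$
CL^f\bigl(\eta+\E'[J;\ \mathcal G_r\text{ fails or }|\gamma|>1/\eta]\bigr).
$$
By Lemma~1, this is uniformly small when $r$ and $\eta$ are small. \qquad$\square$

\medskip
Next we pass to the limit over one cell.

\begin{lemma}
Let $\Pi_n\subset P$ be $d$-dimensional cubes with base vertices $\omega_n\to\omega$ and edges $h_n$, where $h_n\sqrt n\to L>0$. Then $\beta(\Pi_n)$ converges in law, and the limit depends only on $\omega$ and $L$. The oscillation of $i$ on $\Pi_n$ is tight.
\end{lemma}
{\bf Proof.} Parametrize $\Pi_n$ by $z\in[0,1]^d$ and use (4) at $\omega_n$. The family becomes
$$
\Lambda_n+\sum y_{n,s}(z)G_s,
$$
where $\Lambda_n$ is the diagonalization of $\sqrt n\,Q_{\hat\omega_n}$ and the $G_s$ are GOE matrices independent of it. The maps $y_n$ vanish at $0$ and converge in $C^1$ to an injective linear map $y$. Choose $r$ so that all their images lie in the ball of radius $r/2$.

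Fix a small $\epsilon>0$. Split $\Lambda_n$ into the part $\Lambda_n^0$ with eigenvalues in $[-R,R]$ and the remaining part $\Lambda^1_n$. By Proposition~B(b) and Skorokhod's representation, we may assume that three things converge almost surely: the matrix $\Lambda_n^0$, whose size is eventually a constant $m$; the sequence of inverse eigenvalues of $\Lambda_n^1$, in $\ell^2$; and $\tr(\Lambda^1_n)^{-1}$. We may also assume that the $G_s$ are cut out of fixed infinite arrays, independent of all the $\Lambda_n$. By Proposition~B(a), we can choose $R$ so that $r\lim\sigma(\Lambda_n^1)<\epsilon$ with probability at least $1-\epsilon$.

Condition on the spectra, on this event. Write $\sum y_sG_s$ in blocks $Y^0,Y^1,V$ according to the splitting. Put
$$
D_n=\det\bigl(I+(\Lambda_n^1)^{-1}Y^1\bigr),\qquad \mathcal K_n=V^T(\Lambda_n^1+Y^1)^{-1}V .
$$
For a unit vector $\xi\in\mathbb R^m$, the function $\xi^T\mathcal K_n\xi$ has the form of $K$ in (6). By Proposition~A and polarization, $D_n$ and the $m\times m$ matrices $D_n\mathcal K_n$ converge in probability in the norm $\|\cdot\|_r$. Moreover, $\|\lim D_n-1\|_r<1/2$ with probability at least $1-C\epsilon^2$.

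On the latter event, with probability tending to one, the block $\Lambda_n^1+Y^1$ is invertible on the cube. Then $i$ oscillates by at most $m$, which proves the last claim. By Proposition~1(b), $\beta(\Pi_n)$ equals $\beta$ of the family
$$
E_n(z)=\Lambda_n^0+Y^0(y_n(z))-\mathcal K_n(y_n(z)).
$$
These families converge in $C^1$, in probability, to a smooth family
$$
E(z)=\Lambda^0+Y^0(y(z))-\mathcal K(y(z)).
$$

The Gaussian block $Y^0$ is independent of all the other data, including the event chosen above. For $z\ne0$, the number $\langle E(z)x,x\rangle$ is a nonconstant affine function of this block. The matrix $E(0)=\Lambda^0$ is almost surely invertible. By Sard's theorem, almost surely $0$ is a regular value of $\langle E(z)x,x\rangle$ on $F\times\RP^{m-1}$ for every face $F$ of the cube. By the isotopy lemma, all families sufficiently $C^1$-close to $E$ then have the same $\beta$ as $E$.

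We have found one random variable from which $\beta(\Pi_n)$ differs with probability at most $C\epsilon$ for all large $n$. As $\epsilon$ is arbitrary, the laws of $\beta(\Pi_n)$ form a Cauchy sequence in total variation. Interlacing two sequences of cubes shows that the limit depends only on $\omega$ and $L$. \qquad$\square$

\begin{lemma}
$\E\beta(P)\ge c\,n^{d/2}$.
\end{lemma}
{\bf Proof.} We use critical points of $P$ itself, so $f=d$. First we check that $\mathbb P'(H\ge I)\ge c_0$ for a constant $c_0>0$. In an eigenbasis of $\Lambda$,
$$
H=\sum_a\lambda_a^{-1}\xi_a\xi_a^T,
$$
where the $\xi_a$ are independent standard Gaussian vectors in $\mathbb R^d$. By Proposition~B(c) there is $R$ such that, with probability at least $1/2$, both $\sigma(\Lambda)$ and the $d$ smallest positive eigenvalues are at most $R$. Separate the $d$ corresponding terms. The entries of the remaining sum have means and standard deviations at most $CR$, so its norm is at most some $R'$ with probability at least $1/2$. Independently of this, the $d$ separated vectors satisfy $\sum\xi_a\xi_a^T\ge R(R'+1)I$ with a fixed positive probability. This gives $c_0$.

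Fix $r$ with $\mathbb P'(\mathcal G_r)\ge1-c_0/2$. Fix $r_1\le\min(1,r/2)$ so that the remainder in (8) is at most $|y|^2/2$ for $|y|\le r_1$, and put $\eta=r_1/10$. Call a critical point {\it marked} if $\mathcal G_r$ holds, $H\ge I$, and $\eta\le\gamma\le2\eta$. For marked points $J\ge\eta$, and $\gamma$ is independent of the other data. By Proposition~4, the mean number of marked points over $[\frac14,\frac34]^d\times\{1\}$ is at least $cn^{d/2}$.

By (9), marked points are $\delta$-isolated for a fixed $\delta$. So we can select a fixed proportion of them whose neighborhoods $U=\{|y|<r_1\}$ are pairwise disjoint. These neighborhoods lie inside $P$. It remains to produce an independent class in $H^\cdot(B_P,B_{p_0})$ for each selected point.

Over $U$, a smooth change of basis reduces the forms to
$$
\psi(y)x_0^2+|x_+|^2-|x_-|^2,\qquad x_+\in\mathbb R^a .
$$
By (8), $\psi(y_0)>0$ for some $y_0\in U$, while $\psi(y)\le2\eta|y|-|y|^2/2<0$ for $4\eta<|y|<r_1$. The submanifold $\Gamma=B_U\cap\{x_+=0\}$ therefore lies over a compact part of $U$, and is closed in $B_P$. Intersection with $\Gamma$ defines a class in $H^a(B_P,B_{p_0})$. The cycle $\{y_0\}\times\{x_-=0\}\cong\RP^a$ lies in $B_P$ and meets $\Gamma$ transversally at one point. It misses the submanifolds belonging to the other selected points. Hence the classes are independent. \qquad$\square$

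\medskip
We can now finish the proof of Theorem~1. Fix $L\ge1$, put $M=\lceil\sqrt n/L\rceil$, and cut $P$ into $M^d$ equal cubes $\Pi$, one coordinate after another. At the $s$th stage there are fewer than $M^s$ cuts. Each is a box with $s-1$ edges of length $1/M$ and $d-s$ edges of length 1. By (7), the mean values of $\beta$ on all the cuts add up to at most
$$
C\sum_{s=1}^dM^sL^{s-1}n^{\frac{d-s}2}\le Cn^{d/2}/L .
$$
Proposition~1(a) gives
$$
\Bigl|\E\beta(P)-\sum_\Pi\E\beta(\Pi)\Bigr|\le Cn^{d/2}/L .
$$

By Lemmas 2 and 3, the mean of $\beta$ on the cube containing a given point $\omega$ tends to a limit $\phi_L(\omega)$. These means are bounded by (7). Dominated convergence gives
$$
n^{-d/2}\sum_\Pi\E\beta(\Pi)\to L^{-d}\int_P\phi_L .
$$
So the upper and lower limits of $n^{-d/2}\E\beta(P)$ are finite and differ by at most $2C/L$. Since $L$ is arbitrary, the limit exists. It is positive by Lemma~4.

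For the second claim, let $\beta^*$ be the sum of $\beta_j$ over $|j-n/2|>w_n$. By Proposition~1(a),
$$
\E\beta^*(P)\le\sum_\Pi\E\beta^*(\Pi)+Cn^{d/2}/L .
$$
By Proposition~1(c), $\beta_j(\Pi)=0$ if $j$ is farther than $d+1$ from the range of $i$ on $\Pi$. The oscillation of $i$ on $\Pi$ is tight, and $\E(i(p_0)-n/2)^2\le C\log n$ by (10) in Appendix~B. Hence $\beta^*(\Pi)=0$ with probability tending to one, and $\E\beta^*(\Pi)\to0$ by Lemma~2. Apply dominated convergence again and let $L\to\infty$. \qquad$\square$

\medskip
We return to the solution set $X$ of $l$ equations and $k-l$ inequalities.

\begin{theorem}
Let $k\ge3$. There is a constant $0<c_k<\infty$ such that
$$
\E\,b(X)=
\begin{cases}
n+c_k\,n^{\frac{k-1}2}+o\bigl(n^{\frac{k-1}2}\bigr),&l=k,\\[2pt]
\frac n2+2^{l-k}c_k\,n^{\frac{k-1}2}+o\bigl(n^{\frac{k-1}2}\bigr),&l<k.
\end{cases}
$$
If $w_n/\sqrt{\log n}\to\infty$ and $w_n/n\to0$, then
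$$
\sum_{|j-\frac n2|\le w_n}\E\,b_j(X)\sim2^{l-k}c_k\,n^{\frac{k-1}2}.
$$
\end{theorem}
{\bf Proof.} Signed permutations of the coordinates preserve the law of the family and act transitively on the unit boxes. So Theorem~1 applies to all $k2^l$ boxes of $\Omega$. Put $c_k=k2^k\alpha_k$. By Proposition~3, it remains to show that $\E\mathcal R=o(n^{d/2})$.

The proper faces contribute $O(n^{(d-1)/2})$ by (7). Since $d\ge2$, it is enough to check that $\E\Delta=o(n)$. Fix a finite $\epsilon$-net in the unit sphere of $\mathbb R^k$. With probability tending to one, $\|Q_s\|\le3\sqrt n$ for all $s$. By the semicircle law, also with probability tending to one, at every point of the net at least $n/2-C\epsilon n$ eigenvalues lie on each side of the interval $[-4k\epsilon\sqrt n,4k\epsilon\sqrt n]$. Weyl's perturbation inequality then gives $\Delta\le1+C\epsilon n$. As $\Delta\le n+1$ always, the claim follows. \qquad$\square$

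\begin{corollary}
The mean number of connected components of the real plane curve $\det(\omega_1Q_1+\omega_2Q_2+\omega_3Q_3)=0$ is $\frac12c_3n+o(n)$.
\end{corollary}
{\bf Proof.} Take $k=l=3$. We use the known relation between three quadrics and their spectral curve \cite{AgLe,DIK}. The curve is almost surely smooth. If it has $m$ components, it lifts to $2m+O(1)$ circles in the sphere $\Omega$.

In (1), the set $\{i_\epsilon>j\}$ is the whole sphere for $j<\mu=\min i$. For $j\ge\mu$ it is a proper subsurface, so its total Betti number equals the number of its boundary circles. For small $\epsilon$, the boundary circles of all these subsurfaces correspond bijectively to the lifted circles. The only differential that can be nonzero is $E_2^{0,\mu}\to E_2^{2,\mu-1}$, and its rank is at most one. Thus $b(B_\Omega)=2\mu+2m+O(1)$, and (3) gives $b(X)=n+2m+O(\Delta)$. \qquad$\square$

\appendix

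\section{A random determinant}

Let $\Lambda$ be a fixed invertible symmetric matrix of any size. Let $Y(y)=\sum y_sG_s$ and $v(y)=\sum y_sv_s$, where $y\in\mathbb C^f$, $f\le d$, the $G_s$ are GOE matrices, the $v_s$ are standard Gaussian vectors, and all are independent. Define $D$ and $K$ by (6).

\begin{propA}
There is $\tau>0$, depending only on $k$, such that $r\sigma(\Lambda)\le\tau$ implies
$$
\E\|D-1\|_r^2\le Cr^2\sigma(\Lambda)^2,\qquad\E\|DK\|_r^2\le Cr^2 .
$$
Let $\Lambda_n$ be diagonal matrices with $r\sigma(\Lambda_n)\le\tau$, whose rows are labelled by finite subsets of a fixed countable set, and let $G_s,v_s$ be cut out of fixed infinite arrays. Suppose that $\tr\Lambda_n^{-1}$ converges and that the diagonals of $\Lambda_n^{-1}$, extended by zeros, converge in $\ell^2$. Then $D_n$ and $D_nK_n$ converge in mean square in the norm $\|\cdot\|_r$.
\end{propA}
{\bf Proof.} We may assume that $\Lambda^{-1}=\mathrm{diag}(a_i)$. For a set $S$ of indices put $a_S=\prod_{i\in S}a_i$, and let $Y_S$ be the principal submatrix. Let $\xi$ be a standard Gaussian variable and $\zeta=\xi\,(-\sum y_s^2)^{1/2}$.

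In $\E\det Y_S$ only perfect matchings contribute, so $\E\det Y_S=\E\zeta^{|S|}$. Hence
$$
\E\det(A+Y)=\E\det(A+\zeta I)
$$
for diagonal $A$. By orthogonal invariance and analytic continuation, this holds for all complex symmetric $A$.

A polynomial $h(G)$ in Gaussian variables is the Wick ordering of the polynomial $Z\mapsto\E h(G+Z)$; see \cite[Ch.~3]{Ja}. Therefore
$$
D=\sum_Sa_S\,\varphi_S\,\pi_S,\qquad\varphi_S=\E\prod_{i\notin S}(1+\zeta a_i),
$$
where $\pi_S$ is the Wick ordering of $\det Y_S$, that is, its projection onto the Wiener chaos of order $|S|$. Every monomial of $\det Y_S$ contains each index of $S$ exactly twice and no other index. So the $\pi_S$ are pairwise orthogonal.

Let $|S|=m\ge1$. By Hadamard's inequality and the moments of the $\chi^2$ distribution,
$$
\E|\pi_S|^2\le\E\Bigl(\frac1m\sum_{i,i'\in S}|Y_{ii'}|^2\Bigr)^m\le m!\,(C|y|^2)^m .
$$
Put $t=|y|\sigma(\Lambda)$ and suppose $t\le1/2$. We have $|1+w|\le e^{\operatorname{Re}w+|w|^2/2}$ and $|\sum_{i\notin S}a_i|\le\sigma(\Lambda)\sqrt{m+1}$. Hence, for all $m\ge0$,
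$$
\prod_{i\notin S}|1+\zeta a_i|\le e^{t|\xi|\sqrt{m+1}+t^2\xi^2/2}\le e^{(m+1)/2+\xi^2/4},\qquad|\varphi_S|^2\le2e^{m+1}.
$$
Finally, $\sum_{|S|=m}a_S^2\le\sigma(\Lambda)^{2m}/m!$. So the part of $D$ with $|S|=m$ has mean square at most $2e(Ct^2)^m$.

Thus, for some $t_0>0$, the $L^2$-valued holomorphic function $D$ is bounded by a constant on the ball $|y|\sigma(\Lambda)\le t_0$. Since $D(0)=1$, the Schwarz lemma gives $\E|D(y)-1|^2\le Ct^2$ there. By the mean value inequality on the ball of radius $2r$, the first estimate holds whenever $r\sigma(\Lambda)\le t_0/2$.

For the convergence of $D_n$, write
$$
\prod_{i\notin S}(1+\zeta a_i)=e^{\zeta(\tr\Lambda^{-1}-\sum_{i\in S}a_i)}\prod_{i\notin S}(1+\zeta a_i)e^{-\zeta a_i}.
$$
This is a continuous function of $(a,\tr\Lambda^{-1})\in\ell^2\times\mathbb R$. By the bounds above, each $\varphi_S$ converges. For fixed $m$ the vectors $(a_S)_{|S|=m}$ converge in $\ell^2$, and the tails in $m$ are uniformly small. So $D_n(y)$ converges in $L^2$, boundedly on the ball $|y|\le2r$. The mean value inequality gives convergence in $\|\cdot\|_r$.

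To treat $K$, put $\tau=t_0/6$ and add one more row to $\Lambda$, with the diagonal entry $\lambda=r/\tau$. Border $Y$ by $v$ and an independent Gaussian diagonal entry $g(y)$, so that the enlarged matrices are again GOE. The enlarged matrix $\tilde\Lambda$ satisfies $r\sigma(\tilde\Lambda)\le3\tau=t_0/2$. Its determinant (6) is $\tilde D=D\,(1+(g-K)/\lambda)$, and so
$$
DK=gD+\lambda(D-\tilde D).
$$
The claims about $DK$ follow from those about $D$ and $\tilde D$. \qquad$\square$

\section{Eigenvalues near zero}

Let $Q$ be a GOE matrix of size $n$. We use the following known facts.

The mean density of eigenvalues of $Q$ at $0$ is $\rho_n\sim\sqrt n/\pi$. The spectrum of $\sqrt n\,Q$ converges in law, on bounded intervals, to the $\mathrm{Sine}_1$ process. This process is simple and stationary; see \cite{Me} and \cite[Section~3.9]{AGZ}.

Let $\nu(I)$ be the number of eigenvalues of $\sqrt n\,Q$ in an interval $I$, and put $\bar\nu(I)=\frac1\pi\int_I(1-t^2/4n^2)_+^{1/2}dt$. Najnudel and Vir\'ag \cite{NaVi} proved that
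$$
\E\bigl(\nu(I)-\bar\nu(I)\bigr)^2\le C\log\bigl(2+\min(|I|,n)\bigr).\eqno(10)
$$

Denote by $\Lambda^0$ and $\Lambda^1$ the parts of the diagonalized $\sqrt n\,Q$ inside and outside $[-R,R]$. Label the eigenvalues of $\Lambda^1$ by nonzero integers, counting outwards from $\pm R$.

\begin{propB}
{\rm(a)} $\sup_n\E\sigma(\Lambda^1)$ is finite for $R\ge1$ and tends to $0$ as $R\to\infty$.

\noindent{\rm(b)} For fixed $R\ge1$, the matrix $\Lambda^0$, the diagonal of $(\Lambda^1)^{-1}$ as an element of $\ell^2$, and $\tr(\Lambda^1)^{-1}$ converge jointly in law.

\noindent{\rm(c)} Under $\mathbb P'$, the variable $\sigma(\Lambda)$ is tight, and so is the $m$th positive eigenvalue of $\Lambda$ for every fixed $m$.
\end{propB}
{\bf Proof.} (a) By (10), $\E\nu([-t,t])\le Ct$ for $t\ge1$. Hence $\E\tr(\Lambda^1)^{-2}\le C/R$. Moreover,
$$
\tr(\Lambda^1)^{-1}=\int_R^\infty\frac{\nu((R,t])-\nu([-t,-R))}{t^2}\,dt .
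$$
Since $\bar\nu$ is even, (10) bounds the mean absolute value of this integral by $C\int_R^\infty t^{-2}\sqrt{\log(2+t)}\,dt$.

(b) If the eigenvalues outside $[-R',R']$ are discarded, this follows from the convergence to $\mathrm{Sine}_1$. By (a), discarding them has a uniformly small effect in probability when $R'$ is large.

(c) Let $\mathcal A$ be a measurable set of spectra with $n-1$ points. Let $\mathcal N$ count the eigenvalues $\lambda_j\in[-1,1]$ of $\sqrt n\,Q$ for which $(\lambda_i-\lambda_j)_{i\ne j}\in\mathcal A$. The joint density of the eigenvalues of $Q$ is proportional to $\prod_{i<j}|\mu_i-\mu_j|\,e^{-\sum\mu_i^2/4}$. Substitute $\mu_n=z$ and $\mu_i=z+\theta_i$ for $i<n$. At $z=0$ we get the law of $\Lambda/\sqrt n$ under $\mathbb P'$, with total mass $\rho_n$. Therefore
$$
\E\mathcal N=\rho_n\int_{|z|\le n^{-1/2}}\E'\Bigl[e^{-\frac z2\sum\theta_i-\frac{nz^2}4};\ \Lambda\in\mathcal A\Bigr]dz\ge c\,\mathbb P'(\Lambda\in\mathcal A),
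$$
where we paired $z$ with $-z$ and used $\cosh\ge1$. By (10) and the Cauchy--Schwarz inequality,
$$
\mathbb P'(\Lambda\in\mathcal A)\le C\,\mathbb P(\mathcal N\ge1)^{1/2}.
$$

So it suffices to prove tightness for the spectra $(\lambda_i-\lambda_j)_{i\ne j}$ under the GOE law, simultaneously for all $|\lambda_j|\le1$. For the $m$th positive point this follows from (10). As for $\sigma$, the eigenvalues with $|\lambda_i|\le2$ make a tight contribution because the limit process is simple. For the others we use (a) and the inequality $|(\lambda_i-\lambda_j)^{-1}-\lambda_i^{-1}|\le2\lambda_i^{-2}$. \qquad$\square$

\end{document}
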